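\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[breaklinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}

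\begin{document}
\title{Fundamental groups of almost all arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minkowski's theorem that $\Spec(\Z)$ is simply connected was extended to
certain special arithmetic surfaces by Ihara and Bost. We prove an analogue
for almost all plane curves of a given degree and almost all hyperelliptic
curves of a given genus over $\Q$: no nontrivial geometric cover of such a
curve extends to an \'etale cover of a proper model, over any ring of
integers. The bound for the number of exceptions has a power saving. This
follows from a form of Hilbert's irreducibility theorem that is uniform in
the cover. We also give an explicit criterion for individual plane curves.
\end{abstract}

\section*{Introduction}
Let $C$ be a smooth proper geometrically connected curve over a number field
$K$ and let $\cC$ be a \emph{model} of $C$, that is, a proper flat
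$\cO_K$-scheme with generic fiber $C$. If $\cC$ is normal, the
abelianization of $\pi_1(\cC)$ is finite by the work of Katz and Lang
\cite{KL}. The group $\pi_1(\cC)$ itself has been determined only in special
cases, and it is natural to ask what it is for a typical curve. We answer
this question for the standard families of curves over $\Q$, for all models
over all number fields at once.

We say that a finite \'etale cover of $C_{\Qb}$ is \emph{everywhere
unramified} if, for some finite extension $K'$ of $K$, it comes from a finite
\'etale cover of some model of $C_{K'}$. Such covers are classified by a
quotient $\pi_1^{\nr}(C)$ of $\pi_1(C_{\Qb})$. In genus at least $2$, this is
the fundamental group of the stable model of $C$ over the ring of all
algebraic integers (Remark \ref{r.stable}). For $b\in\C^n$ we put $\lvert
b\rvert=\max_i\lvert b_i\rvert$. We say that a property holds for
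\emph{almost all} $b\in\Z^n$ if, for some $\delta>0$, it fails for only
$O(T^{n-\delta})$ of the points with $\lvert b\rvert\le T$.

\begin{theorem}\label{t.main}
Let $(C_b)_{b\in\Z^n}$ be one of the following families.
\begin{enumerate}
\item (Plane curves) The curves of degree $d\ge 3$ in $\PP^2$, where $b$ is
    the list of coefficients of the equation.
\item (Hyperelliptic curves) The complete curves $y^2=P(x)$, where $P$ runs
    through the monic polynomials of degree $d\ge 3$, or through all
    polynomials of degree at most $d$ with $d\ge 4$ even, and $b$ is the
    list of variable coefficients of $P$.
\item (Curves on a surface) The zero loci of $b_1s_1+\dots+b_ns_n$, where
    $s_1,\dots,s_n$ is a basis of the space of sections of a very ample line
    bundle on a smooth projective surface $V$ over $\Q$, with $V_{\Qb}$
    connected and simply connected.
\end{enumerate}
Then, for almost all $b$, the curve $C_b$ is smooth and
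$\pi_1^{\nr}(C_b)=1$.
\end{theorem}

In terms of arithmetic surfaces, the conclusion has the following meaning.

\begin{cor}\label{c.models}
Let $C$ be a curve over $\Q$ with $\pi_1^{\nr}(C)=1$, let $K$ be a number
field, and let $\cC$ be a normal model of $C_K$. Then $\pi_1(\cC)$ is a
quotient of $\Gal(\Qb/K)$. If moreover $C$ has a point over an unramified
extension of $K_v$ for every finite place $v$, then
$\pi_1(\cC)\simeq\pi_1(\Spec(\cO_K))$. In particular, for almost all monic
$P\in\Z[x]$ of a given odd degree $d\ge3$, every normal model over $\Z$ of
the curve $y^2=P(x)$ is simply connected.
\end{cor}

Ihara \cite{Ihara} obtained simply connected arithmetic surfaces from Belyi
maps, using work of Harbater \cite{Harbater} on convergent power series with
integer coefficients. Bost \cite{Bost} extended this to a Lefschetz theorem,
which bounds $\pi_1(\cC)$ in terms of a divisor on $\cC$ that is positive in
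the sense of Arakelov geometry. Bost and Charles \cite{BC} proved finiteness
theorems under hypotheses of the same type. In the opposite direction, Keller
and Pagano \cite{KP} recently applied the Golod--Shafarevich method to
regular arithmetic surfaces over $\Z$ with a section. When the genus is at
least $2$, we know of no earlier result giving even the finiteness of
$\pi_1(\cC)$ for a positive proportion of the curves in one of the families
above.

Theorem \ref{t.main} is deduced from a statement about families whose total
space need not be simply connected.

\begin{theorem}[Uniform specialization]\label{t.family}
Let $B\subseteq\A^n_\Q$ be an open subscheme whose complement has codimension
at least $2$, and let $X\to B$ be a nodal curve such that $X$ is smooth over
$\Q$. Then, for almost all $b\in\Z^n$, we have $b\in B(\Q)$, the fiber $X_b$
is smooth, and every everywhere unramified cover of $X_{b,\Qb}$ is the
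restriction of a finite \'etale cover of $X_{\Qb}$.
\end{theorem}

Hilbert's irreducibility theorem controls the Galois action on the covers of
$X_{b,\Qb}$ of a fixed degree, outside an exceptional set that depends on the
degree. For abelian covers, uniformity in the degree is provided by the
theorems of Duke \cite{Duke} on elliptic curves and of Landesman,
Swaminathan, Tao, and Xu \cite{LSTX} on families of abelian varieties with
big monodromy. In Theorem \ref{t.family}, a single exceptional set works for
all finite groups.

The proof also yields a criterion that can be checked on a given equation.

\begin{theorem}[Individual plane curves]\label{t.explicit}
Let $F\in\Z[x,y]$ be a polynomial of degree $d\ge3$ whose homogenization
defines a smooth curve $C$ over $\Q$ and a nodal curve modulo every prime.
Assume that every critical value of $F\colon\C^2\to\C$ has absolute value
greater than $1$. Then $\pi_1^{\nr}(C)=1$.
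\end{theorem}

The assumption on critical values cannot be dropped (Remark
\ref{r.example}). Our method requires a rational parameter space, and we
prove nothing about general curves of large genus.

As in the work of Harbater, Ihara, and Bost, the arithmetic input is a
rationality criterion. We need only the simplest one: a power series with
integer coefficients and radius of convergence greater than $1$ is a
polynomial. We apply it on the base of the family rather than on the curve.
An everywhere unramified cover of $X_b$ deforms with the curve, and so gives
a branch of a Hurwitz space at $b$ whose Taylor coefficients have
denominators bounded independently of the cover. This branch converges up to
the discriminant, which is usually far away when $b$ is large. It is
therefore polynomial, and the cover spreads over the whole family.

In Section \ref{s.covers}, we compare covers of different models and prove
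Corollary \ref{c.models}. In Section \ref{s.Hurwitz}, we prove the extension
criterion just described and deduce Theorem \ref{t.explicit}. In Section
\ref{s.ss}, we bound the denominators at the primes where the given equation
is not nodal. Theorems \ref{t.family} and \ref{t.main} are proved in Section
\ref{s.spec}, by means of an elementary counting lemma established in an
appendix (Section \ref{s.sieve}).

A \emph{curve} over a field is smooth, proper, and geometrically connected
unless the context indicates otherwise. A \emph{nodal curve} over a scheme is
a proper flat morphism of finite presentation whose geometric fibers are
connected, reduced, of dimension one, and have at most ordinary double
points. The letter $G$ always denotes a finite group. Base points of
fundamental groups are omitted.

\section{Unramified covers}\label{s.covers}
This section collects standard facts on covers of models. We need mainly
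Lemma \ref{l.nodal}, which says that everywhere unramified covers extend to
every nodal model.

We will use two theorems repeatedly. By \emph{purity} \cite[X 3.3]{SGA1},
removing a closed subset of codimension at least $2$ from a regular
Noetherian scheme does not change its category of finite \'etale covers. By
the \emph{lifting theorem} \cite[IX 1.10]{SGA1}, a proper scheme $\cX$ over a
complete Noetherian local ring $R$ has the same finite \'etale covers as its
closed fiber, and hence as $\cX\otimes_R R/I$ for every proper ideal $I$.

\begin{remark}\label{r.Galois}
Any two models of a curve are dominated by a normal model, and the
fundamental group of a normal model is a quotient of that of its generic
fiber. It follows that everywhere unramified covers are stable under finite
sums, fiber products, connected components, and quotients. Thus they are the
covers corresponding to a quotient $\pi_1^{\nr}(C)$ of $\pi_1(C_{\Qb})$. Each
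of them is associated to a connected $G$-torsor on $C_{\Qb}$, for some $G$,
which comes from a $G$-torsor on a model over some ring of integers.
\end{remark}

\begin{lemma}\label{l.regular}
Let $R$ be a domain with fraction field $F$, let $\cX$ be a proper
$R$-scheme, and let $Y$ be a regular integral Noetherian scheme dominating
$\Spec(R)$, equipped with an $F$-isomorphism $Y_F\simeq\cX_F$. Then, for
every $G$-torsor $\cE$ on $\cX$, the torsor $\cE_F$ extends to $Y$.
\end{lemma}

\begin{proof}
Let $y\in Y$ be a point of codimension one. By the valuative criterion, the
morphism from the generic point of $Y$ to $\cX$ extends to
$\Spec(\cO_{Y,y})$. Pulling back $\cE$, we see that $\cE_F$ is unramified at
$y$. We conclude by purity.
\end{proof}

\begin{lemma}\label{l.nodal}
Let $L$ be a finite extension of $\Q$ or $\Q_p$ and let $\cC$ be a nodal
curve over $\cO_L$ with smooth generic fiber $C$. If a $G$-torsor on $C$
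extends to some proper flat model over $\cO_L$, then it extends to $\cC$.
\end{lemma}

\begin{proof}
Let $\tilde\cC\to\cC$ be the minimal desingularization. The torsor extends to
$\tilde\cC$ by Lemma \ref{l.regular}. The geometric fibers of
$\tilde\cC\to\cC$ are points or chains of projective lines \cite[Corollary
10.3.25]{Liu}, so they are connected and simply connected. A proper
surjective morphism with such fibers induces an isomorphism of fundamental
groups \cite[IX 6.11]{SGA1}.
\end{proof}

\begin{remark}\label{r.stable}
Let $\cC$ be a nodal model of $C$ over $\cO_K$ and let $\overline\Z$ be the
ring of algebraic integers. Applying the lemma over all finite extensions of
$K$, we get $\pi_1^{\nr}(C)\simeq\pi_1(\cC\otimes_{\cO_K}\overline\Z)$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c.models}]
Since $\cC$ is normal, the homomorphism $\pi_1(C_K)\to\pi_1(\cC)$ is
surjective. It is trivial on $\pi_1(C_{\Qb})$ by assumption, so it factors
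through $\Gal(\Qb/K)$. A point of $C$ over the maximal unramified extension
of $K_v$ extends to a point of $\cC$ over a strictly Henselian ring. If such
a point exists, the inertia groups at $v$ therefore map trivially to
$\pi_1(\cC)$. If this holds for every $v$, we obtain a surjection
$\pi_1(\Spec(\cO_K))\to\pi_1(\cC)$ whose composite with
$\pi_1(\cC)\to\pi_1(\Spec(\cO_K))$ is the identity. Both maps are then
isomorphisms. The last assertion follows from Theorem \ref{t.main} (2) and
Minkowski's theorem, because the curves in question have a rational point at
infinity.
\end{proof}

\begin{remark}
Assume in the second assertion of the corollary that $K$ is totally imaginary
and that $\cC$ is regular. The reciprocity map from the Chow group
$\mathrm{CH}_0(\cC)$ to the abelianization of $\pi_1(\cC)$ is then an
isomorphism \cite{KS}. Thus pushforward identifies $\mathrm{CH}_0(\cC)$ with
the class group of $K$.
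\end{remark}

\section{Hurwitz spaces}\label{s.Hurwitz}
In this section, we give a criterion for the everywhere unramified covers of
one fiber to extend to a family (Proposition \ref{p.extend}), and we deduce
Theorem \ref{t.explicit}.

We write $z=(z_1,\dots,z_n)$ for the coordinates on $\A^n$. For a finite
extension $L$ of $\Q_p$, we put $R_L=\cO_L[[z]]$ and we let $\Lambda_L$ denote
the localization of $R_L$ at the prime ideal $(z)=(z_1,\dots,z_n)$. The local
ring $\Lambda_L$ has residue field $L$ and completion $L[[z]]$. The morphism
$\Spec(\Lambda_L)\to\A^n_\Q$ factors through every open neighborhood of $0$.

\begin{definition}\label{d.ss}
Let $X$ be a smooth proper family of curves over an open neighborhood of $0$
in $\A^n_\Q$. We say that $X$ is \emph{semistable on the $p$-adic unit
polydisc} if there exist a finite extension $L$ of $\Q_p$, a nodal curve
$\cX$ over $R_L$, and a $\Lambda_L$-isomorphism $\cX_{\Lambda_L}\simeq
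X_{\Lambda_L}$.
\end{definition}

The field $L$ may always be replaced by a finite extension.

\begin{prop}\label{p.extend}
Let $B\subseteq\A^n_\Q$ be an open subscheme whose complement has codimension
at least $2$. Let $f\colon X\to B$ be a proper flat morphism with connected
reduced geometric fibers of dimension one, where $X$ is smooth over $\Q$. Let
$U\subseteq B$ be the largest open subscheme over which $f$ is smooth. Assume
the following:
\begin{enumerate}
\item $U(\C)$ contains the closed polydisc $\lvert z\rvert\le1$.
\item For every prime $p$, the family $X_U$ is semistable on the $p$-adic
    unit polydisc.
\end{enumerate}
Then every everywhere unramified cover of $X_{0,\Qb}$ is the restriction of a
finite \'etale cover of $X_{\Qb}$.
\end{prop}

The rationality criterion will be used twice in the proof, in the following
form.

\begin{lemma}\label{l.poly}
Let $K$ be a number field and let $\varphi\in\cO_K[[z]]$. Assume that there
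exists $\rho>1$ such that, for every embedding $\tau\colon K\to\C$, the
series $\tau\varphi$ is the Taylor series of a holomorphic function on
$\lvert z\rvert<\rho$. Then $\varphi$ is a polynomial.
\end{lemma}

\begin{proof}
By Cauchy's estimates, all but finitely many coefficients $c$ of $\varphi$
satisfy $\lvert\tau c\rvert<1$ for every $\tau$. The norm of such a
coefficient is an integer of absolute value less than $1$, so $c=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.extend}]
By Remark \ref{r.Galois}, it suffices to consider a geometrically connected
$G$-torsor $E$ on $X_{0,K}$ that extends to a model over $\cO_K$, where $K$
is a number field. By (1) and compactness, $U(\C)$ contains a polydisc
$\lvert z\rvert<\rho$ with $\rho>1$.

Let $H=R^1f_*G$ be the \'etale sheaf on $U_K$ associated to the presheaf of
isomorphism classes of $G$-torsors. As $f$ is smooth and proper over $U$ and
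the characteristic is zero, $H$ is locally constant with finite stalks, and
its formation commutes with base change \cite[XII 5.1, XVI 2.2]{SGA4}. We
regard $H$ as a finite \'etale $U_K$-scheme, the Hurwitz space. For every
$U_K$-scheme $S$, a $G$-torsor on $X_S$ has a \emph{class} in $H(S)$. The
class of $E$ is a point $e\in H(K)$ above $0$. It lifts uniquely to a
$U_K$-morphism $\hat e\colon\Spec(K[[z]])\to H$.

Let $v$ be a finite place of $K$, above a prime $p$. Choose $L$ and $\cX$ as
in Definition \ref{d.ss}, with $L\supseteq K_v$. We write $R_v$, $\Lambda_v$,
and $\cX_v$ for $R_L$, $\Lambda_L$, and $\cX$. The restriction of $\cX_v$ to
$z=0$ is a nodal model of $X_{0,L}$, to which $E_L$ extends by Lemma
\ref{l.nodal}. By the lifting theorem, it extends further to a $G$-torsor
$\cE_v$ on $\cX_v$. Let $h_v\in H(\Lambda_v)$ be the class of the restriction
of $\cE_v$ to $X_{\Lambda_v}$. It reduces to $e$ at the closed point. Since
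$H$ is \'etale over $U_K$, the points $h_v$ and $\hat e$ have the same image
in $H(L[[z]])$.

\smallskip
\emph{Step 1. The point $e$ lies on a section $h\in H(U_K)$.} Let $H^\circ$
be the connected component of $H$ containing $e$, and let $\varphi$ be an
element of its function field that is integral over $\cO_K[z]$. As $H^\circ$
is normal, $\varphi$ is a regular function on $H^\circ$. Consider its
expansion $\varphi(\hat e)\in K[[z]]$.

For a finite place $v$, we have $\varphi(\hat e)=\varphi(h_v)\in\Lambda_v$.
This element is integral over the normal domain $R_v$, so it belongs to
$R_v$. Letting $v$ vary, we get $\varphi(\hat e)\in\cO_K[[z]]$. For an
embedding $\tau\colon K\to\C$, the covering $(H\otimes_{K,\tau}\C)(\C)\to
U(\C)$ has a holomorphic section through $\tau e$ over the simply connected
set $\lvert z\rvert<\rho$. The pullback of $\tau\varphi$ by this section has
Taylor series $\tau(\varphi(\hat e))$. By Lemma \ref{l.poly}, $\varphi(\hat
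e)$ is a polynomial.

Expansion at $e$ is injective on $\Gamma(H^\circ,\cO)$, so $\varphi\in K[z]$.
The elements $\varphi$ generate the function field of $H^\circ$ over $K(z)$.
Thus $H^\circ\to U_K$ is an isomorphism, and we let $h$ be its inverse. Note
that $h_v$ is the image of $h$ in $H(\Lambda_v)$ for every $v$.

\smallskip
For a $B_K$-scheme $S$, let us call a $G$-torsor on $X_S$ \emph{admissible}
if its class over $S\times_B U$ is the pullback of $h$. By the definition of
$H$, admissible torsors exist \'etale locally on $U_K$.

\smallskip
\emph{Step 2. Admissible torsors exist on an \'etale neighborhood of every
point $\xi\in B_K$ of codimension one.} We may assume $\xi\notin U_K$. Let
$P\in K[z]$ be an irreducible polynomial defining $\xi$. No conjugate of $P$
vanishes on $\lvert z\rvert<\rho$.

We claim that there is a finite place $v$ such that $P$ is not a unit of
$R_v[1/p]$. A uniformizer of $L$ is a prime element of $R_v$, so
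$R_v[1/p]^\times=L^\times R_v^\times$. If $P$ belongs to this group, then
$P(0)/P\in R_v$. If this were the case for all $v$, then $P(0)/P$ would be a
polynomial by Lemma \ref{l.poly}, which is absurd.

Fix such a $v$. Let $A$ be the localization of $R_v[1/p]$ at a prime ideal of
height one containing $P$, and let $F$ be the fraction field of $R_v$. The
homomorphism $K[z]\to R_v[1/p]$ is regular, namely flat with geometrically
regular fibers. Indeed, $K[z]\to L[z]$ is regular, and so is the completion
$\cO_L[z]\to\cO_L[[z]]$ of an excellent ring \cite[7.8.3]{EGAIV}. By
flatness, the closed point of $\Spec(A)$ maps to $\xi$. Since $X_K$ is
regular, so is $X_A$. Moreover, $X_A$ is flat over $A$ with integral generic
fiber $X_F\simeq(\cX_v)_F$, so it is integral. By Lemma \ref{l.regular},
$(\cE_v)_F$ extends to a $G$-torsor on $X_A$, which is admissible.

Choose strict Henselizations and a local homomorphism $\cO_{B_K,\xi}^{\sh}\to
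A^{\sh}$. The base changes of $X$ to these two rings have the same finite
\'etale covers, by proper base change \cite[XII 5.1]{SGA4}. Thus our torsor
comes from a $G$-torsor over $\cO_{B_K,\xi}^{\sh}$, which spreads out over a
connected \'etale neighborhood of $\xi$. Its class agrees with $h$ at the
generic point, because this can be checked over the fraction field of
$A^{\sh}$. It is therefore admissible.

\smallskip
\emph{Step 3. Gluing.} Let $B'\subseteq B_{\Qb}$ be the open set of points
having an \'etale neighborhood that carries an admissible torsor. It contains
$U_{\Qb}$, and its complement in $\A^n_{\Qb}$ has codimension at least $2$ by
Step 2. Let $S$ be a strict localization of $B'$ and let $\bar\eta$ be a
geometric generic point of $S$. Since $f$ is proper and flat with connected
reduced geometric fibers, the homotopy exact sequence \cite[X 1.4]{SGA1}
shows that
\[\pi_1(X_{\bar\eta})\to\pi_1(X_S)\]
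is surjective. Hence any two admissible torsors on $X_S$ are isomorphic.
Their restriction to $X_{\bar\eta}$ is connected, because $E$ is
geometrically connected and the number of geometric connected components is
locally constant in a smooth proper family. Their automorphism group is thus
the center $Z$ of $G$.

It follows that the admissible torsors form a gerbe on the \'etale site of
$B'$, banded by the constant group $Z$. The obstruction to the existence of a
global object lies in $H^2(B',Z)$ \cite[IV 3.4.2]{Giraud}. On a smooth
variety, cohomology with supports in a closed subset of codimension at least
$2$ vanishes in degrees less than $4$ \cite[VI 9.1]{Milne}. Therefore
$H^2(B',Z)\simeq H^2(\A^n_{\Qb},Z)=0$, and there is an admissible torsor on
$X_{B'}$. As $f$ is flat, this torsor extends to $X_{\Qb}$ by purity. Its
restriction to $X_{0,\Qb}$ has class $e$, so it is isomorphic to $E_{\Qb}$.
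\end{proof}

\begin{proof}[Proof of Theorem \ref{t.explicit}]
Let $\tilde F(x,y,w)$ be the homogenization of $F$, and let
$X\subseteq\PP^2_\Q\times\A^1_\Q$ be defined by $\tilde F+zw^d=0$. Along the
line $w=0$, this equation and its first partial derivatives in $x,y,w$ do not
depend on $z$. Since $C$ is smooth, every fiber of $X\to\A^1_\Q$ is smooth at
its points on this line. Every component of a fiber meets the line, so the
geometric fibers are reduced. They are connected, being plane curves. The
open subset $w\ne0$ of $X$ is dense and isomorphic to $\A^2_\Q$. Thus $X$ is
smooth and $X_{\Qb}$ is simply connected.

Condition (1) of Proposition \ref{p.extend} is the assumption on critical
values. The same equation defines a proper flat scheme over $\Z_p[[z]]$ with
nodal closed fiber. This is a nodal curve, because being nodal is an open
condition on the base. Thus (2) holds, and the proposition shows that every
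everywhere unramified cover of $C_{\Qb}$ is trivial.
\end{proof}

\begin{remark}\label{r.example}
The cubics $y^2+xy=x^3+k$ have $c_4=1$, so they are nodal modulo every prime.
The critical values of $y^2+xy-x^3-k$ are $-k$ and $-k-\frac1{432}$. Thus
Theorem \ref{t.explicit} applies for all integers $k$ with $\lvert
k\rvert\ge2$.

On the other hand, for a nonzero integer $m$, consider the cubic
\[y^2+xy=x^3+m(4x+1)^2.\]
It is nodal modulo $2$. The identity $(2y+x)^2=(4x+1)(x^2+4m(4x+1))$, in
which the two factors are coprime over $\Z[1/2]$, shows that it is smooth
over $\Q$ and nodal modulo every odd prime. For a function $a$ with $1+4a$
invertible, the equation $t^2+t=a$ defines a $\Z/2\Z$-torsor. Take $a=x$ and
$a'=m(4x+1)/x^2$. The open sets on which the two torsors are defined cover
the projective model over $\Z$. On their intersection we have
$a+a'+4aa'=(y/x)^2+y/x$, so the torsors are isomorphic there and can be
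glued. The resulting double cover is geometrically connected, since $4x+1$ is
not a square. Hence $\pi_1^{\nr}\ne1$ for all these curves.
\end{remark}

\section{Semistable reduction}\label{s.ss}
For a positive proportion of the curves in Theorem \ref{t.main}, the given
equation is not nodal modulo some prime. In this section, we show that
condition (2) of Proposition \ref{p.extend} still holds after a change of
scale that is bounded by a polynomial in the parameters. We write
$u=(u_1,\dots,u_n)$ for the coordinates on the parameter space.

\begin{prop}\label{p.radius}
Let $U\subseteq\A^n_\Q$ be a nonempty open subscheme and let $X\to U$ be a
smooth proper family of curves. There exists a nonzero polynomial $D\in\Z[u]$
vanishing on $\A^n_\Q-U$ with the following property. Let $b\in\Z^n$ satisfy
$D(b)\neq0$, let $p$ be a prime, and let $M$ be a nonzero integer with
$v_p(M)\ge v_p(D(b))$. Then the pullback of $X$ by $z\mapsto b+Mz$ is
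semistable on the $p$-adic unit polydisc.
\end{prop}

\begin{proof}
The moduli stack over $\Z$ of stable curves of a given genus with three
marked points admits a finite surjective morphism from a projective
$\Z$-scheme $Y$ \cite[2.24]{deJong}. Let $\cC\to Y$ be the corresponding
nodal curve. After marking three points on the geometric generic fiber of
$X$, we find a finite extension $F$ of $\Q(u)$, a point $y\in Y(F)$, and an
isomorphism $y^*\cC\simeq X_F$.

Write $F=\Q(u)(\theta)$, where the minimal polynomial $\Phi(u,t)$ of $\theta$
is monic in $t$ with coefficients in $\Z[u]$. Put $O=\Z[u][\theta]$. Embed
$Y$ in $\PP^m_\Z$. Reordering the coordinates and clearing denominators, we
may write
\[y=(x_0:\dots:x_m),\qquad x_i\in O,\qquad 0\ne x_0\in\Z[u].\]
Choose a nonzero $D_1\in\Z[u]$ vanishing on $\A^n_\Q-U$, divisible by $x_0$
and by the discriminant of $\Phi$, and such that the isomorphism
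$y^*\cC\simeq X_F$ extends over $(O\otimes\Q)[1/D_1]$. We show that $D=D_1^3$
has the required property.

Put $\Delta=D_1(b)$. Let $L$ be a finite extension of $\Q_p$ containing a
root $\theta_0$ of $\Phi(b,t)$. Then $\theta_0\in\cO_L$. The element
$\gamma=\partial_t\Phi(b,\theta_0)$ divides the discriminant of $\Phi(b,t)$,
so it divides $\Delta$ in $\cO_L$. Thus $\gamma^2\Delta$ divides $M$. By
Taylor's formula,
\[\frac{\Phi(b+Mz,\theta_0+\gamma\Delta w)}{\gamma^2\Delta}
=w+w^2q_1(w)+q_2(z,w),\]
where $q_1\in\cO_L[w]$ and $q_2\in(z)\,\cO_L[z,w]$. By Hensel's lemma for the
$(z)$-adic topology, the right-hand side has a root $w\in(z)R_L$. We obtain a
ring homomorphism
\[\psi\colon O\to R_L,\qquad u\mapsto b+Mz,\qquad
\theta\mapsto\theta_0+\gamma\Delta w.\]
For every $x\in O$, the series $\psi(x)$ is congruent to its constant term
modulo $\Delta\cdot(z)$.

Choose $j$ such that the constant term $c$ of $\psi(x_j)$ has the smallest
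valuation. Then $c$ divides $x_0(b)$, which divides $\Delta$. Hence all the
series $\psi(x_i)/c$ belong to $R_L$, and $\psi(x_j)/c$ is a unit. They
satisfy the homogeneous equations of $Y$, so they define a morphism
$\Spec(R_L)\to Y$. Let $\cX$ be the pullback of $\cC$. The constant term of
$\psi(D_1)$ is $\Delta\ne0$, so $\psi$ extends to a homomorphism
$(O\otimes\Q)[1/D_1]\to\Lambda_L$. By the choice of $D_1$, the curve
$\cX_{\Lambda_L}$ is isomorphic to the pullback of $X$.
\end{proof}

\section{Specialization}\label{s.spec}
In this section, we prove Theorem \ref{t.family} and deduce Theorem
\ref{t.main}. To apply Proposition \ref{p.extend}, we need the change of
scale required by Proposition \ref{p.radius} to be smaller than the distance
to the discriminant. This is ensured by the following lemma, proved in the
appendix.

\begin{lemma}\label{l.sieve}
Let $D\in\Z[u_1,\dots,u_n]$ be a polynomial of total degree $e\ge1$ in which
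$u_n^e$ has a nonzero coefficient, and let $r\in\Z[u_1,\dots,u_{n-1}]$ be
nonzero. For $b\in\Z^n$ with $D(b)r(b)\ne0$, put
\[M(b)=\prod_{p\mid r(b)}p^{v_p(D(b))}.\]
Then, for almost all $b$, we have $D(b)r(b)\ne0$, and $D$ has no zero
$u\in\C^n$ with $\lvert u-b\rvert\le M(b)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t.family}]
The open subscheme $U\subseteq B$ over which $X$ is smooth is nonempty, by
generic smoothness. Let $D$ be the polynomial given by Proposition
\ref{p.radius} for $X_U$. Replacing $D$ by a multiple, we may assume that its
degree $e$ is positive. A change of coordinates in $\mathrm{GL}_n(\Z)$
affects neither the conclusion of that proposition nor the meaning of
``almost all''. Thus we may assume that $u_n^e$ occurs in $D$.

The nodal curve $X\to B$ extends to a nodal curve over an open subscheme
$\cB\subseteq\A^n_\Z$ with $\cB_\Q=B$. Put $\Sigma=\A^n_\Z-\cB$. Since
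$\Sigma_\Q$ has codimension at least $2$, its projection to $\A^{n-1}_\Q$ is
not dense. Hence some nonzero $r\in\Z[u_1,\dots,u_{n-1}]$ vanishes on
$\Sigma_\Q$. Only finitely many irreducible components of $\Sigma$ lie in
positive characteristic. Multiplying $r$ by a nonzero integer, we may
therefore assume that it vanishes on $\Sigma$.

Let $b$ satisfy the conclusion of Lemma \ref{l.sieve} and put $M=M(b)$. We
apply Proposition \ref{p.extend} to the pullback of $X\to B$ by the
automorphism $z\mapsto b+Mz$ of $\A^n_\Q$. Condition (1) holds because $D$
vanishes on the complement of $U$. For $p\mid r(b)$, condition (2) follows
from Proposition \ref{p.radius}. For $p\nmid r(b)$, the reduction of $b$
modulo $p$ lies in $\cB$. The morphism $\Spec(\Z_p[[z]])\to\A^n_\Z$ given by
$b+Mz$ then factors through $\cB$, and (2) holds with $L=\Q_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
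It suffices to construct in each case a nodal curve $X\to B$ as in Theorem
\ref{t.family}, with fibers $C_b$, such that $X_{\Qb}$ is simply connected.
Note that (1) is a special case of (3).

(3) Let $\overline X\subseteq V\times\A^n_\Q$ be defined by $\sum_i
u_is_i=0$. It is a vector bundle over $V$, so it is smooth of dimension $n+1$
and geometrically simply connected. Let $B\subseteq\A^n_\Q-\{0\}$ be the open
subscheme over which the fibers are nodal curves, and let $X=\overline X_B$.
In characteristic zero, every very ample linear system contains a Lefschetz
pencil \cite[XVII 2.5]{SGA7II}. Such a pencil spans a plane meeting the
closed cone $\A^n-B$ only at the origin. Thus this cone has codimension at
least $2$. The fibers of $\overline X\to\A^n$ have dimension $1$, except for
the fiber $V$ at the origin, and $n\ge3$. It follows that $\overline X-X$ has
codimension at least $2$, and $X_{\Qb}$ is simply connected by purity.

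(2) Let $d'$ be the even integer in $\{d,d+1\}$ and put $\tilde
P(x,w)=w^{d'}P(x/w)$. Let $B\subseteq\A^n_\Q$ be the open subscheme where
$\tilde P$ vanishes to order at most $2$ at every point of $\PP^1$. Let $X\to
B$ be the family of double covers $y^2=\tilde P(x,w)$ of $\PP^1$, which is a
nodal curve. Vanishing to order $3$ at a given finite point imposes three
independent linear conditions on the coefficients. Vanishing to order $3$ at
infinity is impossible in the monic case and imposes three conditions in the
other case. Thus the complement of $B$ has codimension at least $2$.

On the chart $w=1$, we can solve the equation for the constant coefficient of
$P$. This identifies a dense open subscheme of $X$ with the complement in
$\A^{n+1}_\Q$ of a closed subset of codimension at least $2$. On the chart
$x=1$, the equation is $y^2=1+O(w)$ or $y^2=w+O(w^2)$ in the monic case, and
$y^2=u_0+O(w)$ in the other case, where $u_0$ is the leading coefficient. So
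$X$ is also smooth along $w=0$. Since $X_{\Qb}$ is smooth and has a dense
simply connected open subscheme, it is simply connected.
\end{proof}

\begin{remark}
Theorem \ref{t.family} fails if the singular fibers are not assumed to be
nodal. Let $E$ be an elliptic curve over $\Q$ with $\pi_1^{\nr}(E)\ne1$, as
in Remark \ref{r.example}, and let $X$ be the minimal resolution of
$(E\times\A^1)/\{\pm1\}$, fibered over $\A^1/\{\pm1\}\simeq\A^1$. The surface
$X_{\Qb}$ is simply connected. Its smooth fibers are the quadratic twists of
$E$, and they all have the same group $\pi_1^{\nr}$ as $E$.
\end{remark}

\section{Appendix: A counting lemma}\label{s.sieve}
We prove Lemma \ref{l.sieve} with $\delta=1/(8e)$, without attempting to
optimize the exponent. The treatment of large primes is the argument of
Ekedahl's sieve \cite{Ekedahl} (cf.\ \cite[Theorem 3.3]{Bhargava}). Implied
constants depend only on $D$ and $r$.

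\begin{proof}[Proof of Lemma \ref{l.sieve}]
Let $a$ be the coefficient of $u_n^e$ in $D$, and assume $T>\lvert a\rvert$.
We consider points $b=(b',b_n)$ with $\lvert b\rvert\le T$, and we discard
the $O(T^{n-1})$ points with $D(b)r(b)=0$. If the conclusion fails for one of
the remaining points, then one of the following holds:
\begin{itemize}
\item[(a)] $D$ has a complex zero within distance $T^{1/2}$ of $b$;
\item[(b)] $M(b)$ has a divisor $m$ with $T^{1/2}<m\le T$;
\item[(c)] $M(b)$ has a prime factor $p>T$.
\end{itemize}
Indeed, if (a) does not hold, then $M(b)>T^{1/2}$. A prime factor of $M(b)$
larger than $T^{1/2}$ gives (b) or (c). If there is none, we obtain (b) by
multiplying prime factors one at a time until the product exceeds $T^{1/2}$.

In case (a), the mean value inequality gives $\lvert D(b)\rvert\ll
T^{e-1/2}$. For fixed $b'$, the integer $b_n$ is then within $O(T^{1-1/(2e)})$
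of one of the $e$ complex roots of $D(b',\cdot)$. There are $O(T^{n-1/(2e)})$
such points.

For (b), let $\mu(m)$ be the proportion of $b\in(\Z/m\Z)^n$ such that $m$
divides $D(b)$ and every prime factor of $m$ divides $r(b)$. This function is
multiplicative. For $k\ge1$ we have
\[\mu(p^k)\ll p^{-2},\qquad \mu(p^k)\ll p^{-k/e}.\]
The first bound holds because, for large $p$, the polynomial $r$ vanishes
modulo $p$ at a proportion $O(1/p)$ of the points $b'$, and $D(b',\cdot)$ has
at most $e$ roots modulo $p$. For the second, note that if $p^k$ divides
$D(b)$, then $b_n$ is within $p$-adic distance $(p^{-k}/\lvert
a\rvert_p)^{1/e}$ of one of the $e$ roots of $D(b',\cdot)$ in
$\overline{\Q_p}$. Combining the two bounds, we get $\mu(p^k)\ll
p^{-4/3-k/(3e)}$. Therefore
\[\sum_{m\ge1}\mu(m)\,m^{1/(4e)}
=\prod_p\Bigl(1+\sum_{k\ge1}\mu(p^k)\,p^{k/(4e)}\Bigr)
=\prod_p\bigl(1+O(p^{-4/3})\bigr)<\infty.\]
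For $m\le T$, each residue class modulo $m$ contains $O((T/m)^n)$ of our
points. The number of points in case (b) is thus
\[\ll T^n\sum_{m>T^{1/2}}\mu(m)\ll T^{n-1/(8e)}.\]

In case (c), fix $b'$. The nonzero integer $r(b')$ is bounded by a fixed
power of $T$, up to a constant, so it has $O(1)$ prime factors $p>T$. For
each of them, the congruence $D(b',b_n)\equiv0\pmod p$ has $O(1)$ solutions
with $\lvert b_n\rvert\le T$, because $p$ does not divide $a$. This case
contributes $O(T^{n-1})$ points.
\end{proof}

\end{document}
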